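\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\epsilon}

\title{Minimal surfaces, volume and scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The area of a two-sphere bounds the length of its shortest closed geodesic. In higher dimensions, the volume is known to bound the area of some minimal hypersurface when the Ricci curvature is nonnegative. We show that scalar curvature is enough in dimension three. Every closed three-manifold of volume $V$ with nonnegative scalar curvature contains a closed embedded minimal surface of area at most $400\,V^{2/3}$. It also satisfies a width-volume inequality, with optimal dependence on the first Betti number. In particular, a lower bound for the area of minimal surfaces prevents collapse, as predicted by the compactness conjecture of Gromov and Sormani. The proofs rest on an average gradient estimate for the Green's function of a domain with free boundary.
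\end{abstract}

\maketitle

\section{Introduction}

A basic problem in geometry is to bound the size of a minimal submanifold by the volume of the ambient space. Croke showed that every two-sphere has a closed geodesic of length at most $31\sqrt{\Area}$, \cite{Cr}. The corresponding problem for minimal hypersurfaces is open in general, see \cite{NR}, and the known volume bounds go through Ricci curvature. We will solve it in dimension three under nonnegative scalar curvature.

Let $M^3$ be a closed connected Riemannian manifold with volume $V$ and scalar curvature $S$, and set $S_-=\max\{-S,0\}$. We write $|E|$ for the volume of a set and $P(E)$ for its perimeter. A \emph{sweepout} is an $L^1$-continuous path of sets $E_s$ from $\emptyset$ to $M$ whose perimeters do not concentrate.\footnote{That is, $\sup_{s,z}P(E_s;B_r(z))\to0$ as $r\to0$.} The \emph{width} $W$ is the infimum of $\sup_sP(E_s)$ over all sweepouts. By the Almgren--Pitts theory, $M$ contains a smooth closed embedded minimal surface of area at most $W$; see proposition $2.2$ in \cite{IMN}.

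Guth proved a width-volume inequality for Euclidean domains, \cite{G}. Glynn-Adey--Liokumovich, \cite{GL}, and Sabourau, \cite{Sa}, proved one in every dimension for closed manifolds that are conformal to a metric with $\Ric\geq0$; in dimension three it reads $W\leq C\,V^{2/3}$. Some hypothesis is needed, since there are three-spheres with volume one and arbitrarily large width, \cite{PS}. Our first theorem involves only the scalar curvature:

\begin{Thm}\label{t:min}
Every closed $M^3$ contains a closed embedded minimal surface $\Sigma$ with
\begin{align}
\Area(\Sigma)\leq 400\,V^{\frac23}\left(1+\int_M S_-^{\frac32}\right)^{\frac13}.
\end{align}
\end{Thm}

The bound is $400\,V^{2/3}$ when $S\geq0$, and it is at most $C\,(V^{2/3}+V)$ when $S\geq-6$. When $S>0$, area bounds of order $1/\min S$ were proven in \cite{MN,Sg,LM}. Those do not see the volume, and they degenerate as $\min S\to0$.

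The compactness conjecture of Gromov and Sormani, \cite{So}, concerns closed three-manifolds with $S\geq0$, bounded volume and diameter, and a lower bound for the area of closed minimal surfaces. It predicts three-dimensional limits, so it requires that the volumes stay away from zero. As far as we know, this had been verified only in the presence of symmetry, as in \cite{PTW}. Theorem \ref{t:min} gives this part of the conjecture in general, without a diameter bound:

\begin{Cor}\label{c:collapse}
If $M^3$ has $S\geq0$ and every closed embedded minimal surface has area at least $a$, then $V\geq a^{3/2}/8000$.
\end{Cor}

The second theorem is the width-volume inequality.

\begin{Thm}\label{t:width}
There is a universal constant $C$ so that if $M^3$ has $S\geq0$, then
\begin{align}
W\leq C\,\left(1+b_1(M)\right)^{\frac13}\,V^{\frac23}.
\end{align}
\end{Thm}

This is a three-dimensional version of the inequality of Balacheff--Sabourau for surfaces, \cite{BS}. The power of the Betti number cannot be lowered. Indeed, connected sums of unit spheres along cubic expander graphs have $S>0$, while $V$, $b_1$ and $W$ are all comparable to the number of vertices.

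Both theorems come from one proposition, which uses a notion borrowed from graph theory, \cite{RS}. Let $N^3$ be compact, possibly with boundary, and measure perimeter in the interior of $N$. A \emph{tangle of order $a>0$} is a collection of sets of perimeter at most $a$, called \emph{small}, so that:
\begin{enumerate}
\item[(T1)] If $P(E)\leq a$, then $E$ or $N\setminus E$ is small.
\item[(T2)] There is a $\delta>0$ so that $|N\setminus(E_1\cup E_2\cup E_3)|>\delta$ for all small $E_1,E_2,E_3$.
\end{enumerate}

\begin{Pro}\label{p:tangle}
Let $N^3$ be compact and connected, with empty or minimal boundary, and suppose that it has a tangle of order $a$. Let $m\geq1$ be such that every surface $\Sigma$ dividing $N$ into two connected pieces has at most $m+\Area(\Sigma)/a$ components. Then
\begin{align}
a\leq 50\,|N|^{\frac23}\left(m+\int_N S_-^{\frac32}\right)^{\frac13}.
\end{align}
\end{Pro}

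One can always take $m=1+b_1(N)$. This is because a dividing surface with $n$ components gives a map from $N$ to a graph with two vertices and $n$ edges, and the map is onto on $\pi_1$.

The idea behind Proposition \ref{p:tangle} is due to Colding and Minicozzi, \cite{CM}. On an open three-manifold with $S\geq0$, one end and $b_1=0$, they bound the gradient of the Green's function on average over each level set, and they note that this forces the level sets to be large. Their argument keeps a trace-free Hessian term that vanishes on Euclidean space, and it needs the gradient to decay at infinity. A closed manifold has no infinity. We use instead the Green's function of the small set that best trades resistance against perimeter. The boundary of this set satisfies $|\nabla u|^2=\lambda\,H$, and this equation takes the place of the decay.

The proposition also shows that any mass distribution can be cut efficiently.

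\begin{Cor}\label{c:cut}
If $\mu$ is an absolutely continuous probability measure on $M^3$, then there is a set $E$ with $\frac14\leq\mu(E)\leq\frac34$ and
\begin{align}\label{e:cut}
P(E)\leq 51\,V^{\frac23}\left(1+b_1(M)+\int_M S_-^{\frac32}\right)^{\frac13}.
\end{align}
\end{Cor}

Monotonicity formulas for the Green's function go back to Colding, \cite{C}, for Ricci curvature. For scalar curvature they are due to Munteanu--Wang, \cite{MW}, and use the level set identity of Stern, \cite{St}. Recently, Yan--Zhu, \cite{YaZ}, and You--Zhang, \cite{YoZ}, applied harmonic functions to the topology of open three-manifolds, and Manea, \cite{Mn}, found monotone quantities on closed ones with $S>0$. In the asymptotically flat setting, inverse mean curvature flow gives a reverse isoperimetric inequality, \cite{Sh}, and bounds for min-max values, \cite{MZ}. Free boundary problems that combine Dirichlet energy and perimeter were introduced in \cite{ACKS}, and our regularity argument follows \cite{DV}.

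\section{The gradient estimate}\label{s:grad}

This section proves an average gradient estimate for a Green's function with a free boundary.

Let $N^3$ be compact and connected, with a metric that is a product near $\partial N$. Let $\hat N$ be its double, or $N$ itself if $N$ is closed. Sets and functions are extended to $\hat N$ by reflection, and they are called smooth if the extension is smooth. Boundaries of subsets are taken relative to $N$.

Let $B$ be a small geodesic ball in the interior of $N$, and let $H_B>0$ be the maximum of the mean curvature of $\partial B$. Let $\Omega\neq N$ be a smooth connected domain containing $\overline B$, and set $D=\overline\Omega\setminus B$. Suppose that $u$ is smooth and harmonic on $D$, vanishes on $\partial\Omega$, equals a constant $T>0$ on $\partial B$, and has flux one through its level sets. Thus $u$ is a Green's function whose pole has been thickened to $B$. By the coarea formula,
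\begin{align}\label{e:flux}
\int\psi(u)\,|\nabla u|^2=\int_0^T\psi(t)\,dt
\end{align}
for bounded $\psi$. Let $n(t)$ be the number of components of $\{u=t\}$.

Given $\tau>0$, define the regularized distance $b=(\tau+u)^{-1}$ and set
\begin{align}
I=\tau\int_D b^4\,|\nabla u|^3 .
\end{align}
In terms of the quantity $A_1(r)=r^{-2}\int_{b=r}|\nabla b|^2$ from \cite{CM}, we have $I=\tau\int A_1(r)\,dr$. So $I$ is the average of $A_1$ over $0<r<1/\tau$.

\begin{Pro}\label{p:grad}
Let $H$ be the outward mean curvature of $\partial\Omega$. If $|\nabla u|^2=\lambda\,H$ on $\partial\Omega$ for a constant $\lambda>0$, then
\begin{align}
I\leq\frac{2\,\lambda}{\tau^3}+\frac23\int_N S_-^{\frac32}+8\,\pi\,\tau\int_0^T\frac{n(t)\,dt}{(\tau+t)^2}+\frac{2\,\tau\,H_B}{T^2}\,.
\end{align}
\end{Pro}

\subsection{A vector field with large divergence}

For $0<\kappa<1$, set $\phi=(|\nabla u|^2+\kappa)^{1/2}$ and
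\begin{align}
X=b^2\,\nabla\phi-2\,b^3\,\phi\,\nabla u\,.
\end{align}
With $1$ in place of the coefficient $2$, this vector field leads to the monotonicity formula of \cite{MW}. The larger coefficient converts the Hessian term into a positive multiple of the integrand of $I$. Let $K$ be the Gauss curvature of the level sets.

\begin{Lem}\label{l:X}
On $D$ we have $\dv X\geq-C\,|\nabla u|$, with $C$ independent of $\kappa$. Where $\nabla u\neq0$,
\begin{align}\label{e:divX}
\dv X\geq\frac23\,b^4\,|\nabla u|^3+b^2\left(\frac S2-K\right)\frac{|\nabla u|^2}{\phi}\,.
\end{align}
\end{Lem}

\begin{proof}
Since $\nabla b=-b^2\,\nabla u$ and $\Delta u=0$,
\begin{align}\label{e:div1}
\dv X=b^2\,\Delta\phi-4\,b^3\,\langle\nabla u,\nabla\phi\rangle+6\,b^4\,\phi\,|\nabla u|^2 .
\end{align}
We have $\phi\,\nabla\phi=\Hess_u(\nabla u)$, and the Bochner formula gives
\begin{align}\label{e:boch}
\phi\,\Delta\phi=|\Hess_u|^2-|\nabla\phi|^2+\Ric(\nabla u,\nabla u)\,.
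\end{align}
The first claim follows because $|\nabla\phi|\leq|\Hess_u|$ and $\Hess_u$ is bounded.

Where $\nabla u\neq0$, the Gauss equation for the level sets of a harmonic function reads (see \cite{St})
\begin{align}
\Ric(\nabla u,\nabla u)=\left(\frac S2-K\right)|\nabla u|^2+|\nabla|\nabla u||^2-\frac12\,|\Hess_u|^2 .
\end{align}
Since $|\nabla\phi|\leq|\nabla|\nabla u||$, it follows from \eqref{e:boch} that
\begin{align}\label{e:stern}
\phi\,\Delta\phi\geq\frac12\,|\Hess_u|^2+\left(\frac S2-K\right)|\nabla u|^2 .
\end{align}
The Hessian is symmetric and trace-free, so $|\Hess_u(v)|^2\leq\frac23\,|\Hess_u|^2$ for each unit vector $v$. Therefore,
\begin{align}\label{e:kato}
4\,b^3\,|\langle\nabla u,\nabla\phi\rangle|&\leq4\,\sqrt{2/3}\;b^3\,\frac{|\nabla u|^2\,|\Hess_u|}{\phi}\notag\\
&\leq\frac{b^2\,|\Hess_u|^2}{2\,\phi}+\frac{16}{3}\,b^4\,\phi\,|\nabla u|^2 .
\end{align}
Putting \eqref{e:stern} and \eqref{e:kato} into \eqref{e:div1} gives \eqref{e:divX}.
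\end{proof}

\subsection{The boundary terms}

The free boundary condition controls the flux of $X$ through $\partial\Omega$, with no a priori bound for $|\nabla u|$ there.

\begin{proof}[Proof of Proposition \ref{p:grad}]
By the Hopf lemma, $\nabla u\neq0$ on $\partial\Omega$ and on $\partial B$. Let $\nu$ be the outward normal of $D$, and let $X_0$ be the limit of $X$ on these boundaries as $\kappa\to0$. On $\partial\Omega$, harmonicity gives $\partial_\nu|\nabla u|=-H\,|\nabla u|$. Hence
\begin{align}
\langle X_0,\nu\rangle=\frac{|\nabla u|}{\tau^2}\left(\frac{2\,|\nabla u|}{\tau}-\frac{|\nabla u|^2}{\lambda}\right)\leq\frac{\lambda}{\tau^4}\,|\nabla u|\,.
\end{align}
On $\partial B$ we have $\partial_\nu|\nabla u|\leq H_B\,|\nabla u|$ and $\partial_\nu u>0$, so $\langle X_0,\nu\rangle\leq T^{-2}\,H_B\,|\nabla u|$. On $\partial N$, the field $X$ is tangential by symmetry. As $u$ has flux one, the total flux of $X_0$ is at most $\lambda\,\tau^{-4}+H_B\,T^{-2}$.

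A regular level set is closed or has geodesic boundary, so Gauss--Bonnet gives $\int_{u=t}K\leq4\,\pi\,n(t)$. By Sard's theorem, the critical values lie in an open set $U$ of arbitrarily small length $|U|$. By \eqref{e:flux},
\begin{align}
\int_{u\in U}|\nabla u|\leq\left(|N|\,|U|\right)^{\frac12}.
\end{align}
Apply the divergence theorem to $X$, using the first claim of Lemma \ref{l:X} on $\{u\in U\}$ and \eqref{e:divX} on the rest. Let $\kappa\to0$, use the coarea formula for the term containing $K$, and then let $|U|\to0$. This gives
\begin{align}
\frac23\int_D b^4\,|\nabla u|^3\leq\frac{\lambda}{\tau^4}+\frac{H_B}{T^2}+4\,\pi\int_0^T\frac{n(t)\,dt}{(\tau+t)^2}+\frac12\int_D S_-\,b^2\,|\nabla u|\,.
\end{align}
Young's inequality and $b\leq1/\tau$ give
\begin{align}
\frac12\,S_-\,b^2\,|\nabla u|\leq\frac{1}{3\,\tau}\,S_-^{\frac32}+\frac16\,b^4\,|\nabla u|^3 .
\end{align}
Absorb the last term and multiply by $2\,\tau$.
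\end{proof}

An upper bound for $I$ is a lower bound for the volume. Namely, \eqref{e:flux} and H\"older's inequality give
\begin{align}\label{e:vol}
\int_0^T\frac{dt}{(\tau+t)^{8/3}}=\int_D b^{\frac83}\,|\nabla u|^2\leq\left(\frac I\tau\right)^{\frac23}|N|^{\frac13}.
\end{align}

\section{Tangles and volume}\label{s:tangle}

We now use a tangle to construct a domain as in Section \ref{s:grad}, and then prove Proposition \ref{p:tangle}.

We first reduce to a product metric near $\partial N$, as in \cite{Mi}. Write the metric near $\partial N$ as $dr^2+g_r$, and replace $g_r$ by $g_{f(r)}$. Here $f$ vanishes near $0$ and $f(r)=r$ for $r\geq\kappa$, while $0\leq f\leq\kappa$ and $|f'|+\kappa\,|f''|\leq C$ on $[0,\kappa]$. The only term in the new scalar curvature that is not obviously bounded is a multiple of $f''$ times the old mean curvature of $\{r=f\}$. That mean curvature is $O(\kappa)$ because $\partial N$ is minimal. So, as $\kappa\to0$, the metrics converge uniformly and $\int S_-^{3/2}$ converges. The hypotheses of the proposition hold for the new metrics with order tending to $a$. We may thus assume that $N$ is as in Section \ref{s:grad}.

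\subsection{Small sets}

By (T2), $N$ is not small, so $\emptyset$ is. The next lemma says that smallness passes to subsets, unions and nearby sets.

\begin{Lem}\label{l:small}
If $E_1$ and $E_2$ are small, $P(F)\leq a$ and $|F\setminus(E_1\cup E_2)|\leq\delta$, then $F$ is small.
\end{Lem}

\begin{proof}
Otherwise, $E_1$, $E_2$ and $N\setminus F$ would violate (T2).
\end{proof}

\subsection{The optimal domain}

Fix an interior point $x$, and let $B=B_\eps(x)$ with $\eps$ small. For a set $F$ with $|N\setminus F|>0$, define the \emph{resistance}
\begin{align}
R(F)=\sup_v\left(2\,T(v)-\int_N|\nabla v|^2\right).
\end{align}
The supremum is over $v\in H^1(N)$ that vanish almost everywhere off $F$ and equal a constant $T(v)$ on $B$. By the Poincar\'e inequality, there is a unique maximizer $u$, which we call the potential of $F$. Write $T=T(u)$. Truncation shows that $0\leq u\leq T$. Varying $u$ in the direction $\int_0^u\psi$ shows that \eqref{e:flux} holds. In particular, $R(F)=T$.

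Set
\begin{align}
\lambda=\frac{64\,|N|}{a^3}\qquad\text{and}\qquad J(F)=\lambda\,P(F)-R(F)\,.
\end{align}
With this choice of $\lambda$, the functional $J$ prefers perimeters well below $a$:

\begin{Lem}\label{l:trunc}
If $|N\setminus F|>0$ and $P(F)>a/2$, then there is a set $F'\subset F$ with $P(F')\leq a/4$ and $J(F')<J(F)$.
\end{Lem}

\begin{proof}
Set $t_1=16\,|N|/a^2=\lambda\,a/4$. If $R(F)\leq t_1$, then $J(F)>0$ and we take $F'=\emptyset$. Otherwise, let $u$ be the potential of $F$. The coarea formula, Cauchy--Schwarz and \eqref{e:flux} give
\begin{align}
\int_0^{t_1}P(\{u>t\})\,dt\leq\left(|N|\,t_1\right)^{\frac12}=\frac a4\,t_1\,.
\end{align}
So $F'=\{u>t\}$ has $P(F')\leq a/4$ for some $t\in(0,t_1)$. Testing with $(u-t)_+$ gives $R(F')\geq R(F)-t$. Thus $J(F')\leq\lambda\,a/2-R(F)<J(F)$.
\end{proof}

\begin{Lem}\label{l:exist}
There is a small set $E$ with $P(E)\leq a/2$ that minimizes $J$ among small sets. Moreover,
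\begin{align}\label{e:locmin}
J(E)\leq J(F)\quad\text{whenever}\quad|F\setminus E|\leq\delta\,.
\end{align}
For small $\eps$, we have $R(E)\geq c/\eps$ with $c>0$ independent of $\eps$.
\end{Lem}

\begin{proof}
The small sets are compact in $L^1$, by BV compactness and Lemma \ref{l:small}. Their complements have volume more than $\delta$, so their potentials are bounded in $H^1$ for fixed $\eps$. Passing to weak limits shows that $R$ is bounded and upper semicontinuous on small sets. Hence a minimizer $E$ exists, and $P(E)\leq a/2$ by Lemmas \ref{l:trunc} and \ref{l:small}.

If $|F\setminus E|\leq\delta$, then $|N\setminus F|>0$. By Lemma \ref{l:trunc}, we may assume that $P(F)\leq a/2$. Then $F$ is small by Lemma \ref{l:small}, and \eqref{e:locmin} follows. Finally, $B_{2\eps}(x)$ is small, so $R(E)\geq-J(E)\geq-J(B_{2\eps}(x))\geq c/\eps$.
\end{proof}

The next lemma is proven in Appendix \ref{s:app}.

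\begin{Lem}\label{l:reg}
For small $\eps$, the set $E$ agrees almost everywhere with a smooth open set $\Omega\supset B_{2\eps}(x)$. Its potential $u$ is smooth and harmonic on $\overline\Omega\setminus B$, vanishes on $\partial\Omega$, and satisfies $|\nabla u|^2=\lambda\,H$ there.
\end{Lem}

The tangle is used once more, to control the topology of the level sets.

\begin{Lem}\label{l:conn}
The set $\Omega$ is connected, and each regular level set $\{u=t\}$ with $0<t<T$ divides $N$ into two connected pieces.
\end{Lem}

\begin{proof}
The potential vanishes on any component of $\Omega$ that misses $B$. Removing such a component would lower $J$, so $\Omega$ is connected.

Let $Y$ be a component of $N\setminus\Omega$. If $Y$ were small, then $\Omega\cup Y$ would be a small set with less perimeter than $\Omega$ and no less resistance. So $Y$ is not small, and $N\setminus Y$ is. If there were a second component $Y'$, then the small sets $N\setminus Y$ and $N\setminus Y'$ would cover $N$. Hence $N\setminus\Omega$ is connected.

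By the maximum principle on $\hat N$, every component of $\{u>t\}$ contains $B$ and every component of $\{u<t\}$ contains $N\setminus\Omega$.
\end{proof}

\subsection{The volume bound}

\begin{proof}[Proof of Proposition \ref{p:tangle}]
By Lemmas \ref{l:reg} and \ref{l:conn}, Proposition \ref{p:grad} applies to $\Omega$ and $u$. Set
\begin{align}
\tau=\frac{100\,|N|}{a^2}\qquad\text{and}\qquad y=\frac{a^3}{|N|^2}\,.
\end{align}
Lemma \ref{l:conn} gives $n(t)\leq m+\Area(\{u=t\})/a$ for almost every $t$. The coarea formula, Cauchy--Schwarz and \eqref{e:flux} then give
\begin{align}
\tau\int_0^T\frac{n(t)\,dt}{(\tau+t)^2}\leq m+\frac\tau a\int_D b^2\,|\nabla u|\leq m+\frac\tau a\left(\frac{|N|}{3\,\tau^3}\right)^{\frac12}=m+\frac1{\sqrt{300}}\,.
\end{align}
Let $\eps\to0$. Since $T\geq c/\eps$ and $H_B\leq3/\eps$, the last term in Proposition \ref{p:grad} tends to zero. As $m\geq1$, we get
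\begin{align}
\limsup_{\eps\to0}I\leq\frac{128}{10^6}\,y+\frac23\int_N S_-^{\frac32}+27\,m\,.
\end{align}
On the other hand, \eqref{e:vol} gives
\begin{align}
\liminf_{\eps\to0}I\geq\left(\frac35\right)^{\frac32}\left(\tau^3\,|N|\right)^{-\frac12}\geq\frac{464}{10^6}\,y\,.
\end{align}
Together, these give $y\leq81000\,(m+\int_N S_-^{3/2})$, and $81000<50^3$.
\end{proof}

\section{The main theorems}

It remains to produce tangles. Roughly speaking, a set will be small if it can be swept out cheaply. Throughout this section, $P$ is the perimeter in $M$.

\subsection{Chains}

Fix a small $\eta>0$. A \emph{chain} is a finite sequence of sets $E_0,\dots,E_k$ with $|E_i\triangle E_{i+1}|\leq\eta$. Its \emph{height} is $\max_iP(E_i)$. Let $w(E)$ be the infimum of the heights of chains from $\emptyset$ to $E$. Building $E$ first and then adding $F$ shows that
\begin{align}\label{e:union}
w(E\cup F)\leq\max\{w(E),\,P(E)+w(F)\}\,.
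\end{align}

\begin{Lem}\label{l:interp}
There is a constant $C_M$, independent of $\eta$, so that $W\leq2\,w(M)+C_M\,\eta^{2/3}$.
\end{Lem}

\begin{proof}
Suppose that $|E\triangle F|\leq\eta$, and set $\ell=\eta^{1/3}$. Cover $M$ by balls $B_\ell(z_i)$ whose doubles have bounded overlap. By the coarea formula, we can choose $r_i\in(\ell,2\ell)$ so that
\begin{align}
\sum_i\Area\left(\partial B_{r_i}(z_i)\cap(E\triangle F)\right)\leq C\,\eta/\ell\,.
\end{align}
Let $U$ grow from $\emptyset$ to $M$ by expanding these balls one at a time, from radius $0$ to radius $r_i$. The sets $(E\setminus U)\cup(F\cap U)$ form a continuous path from $E$ to $F$. Their boundaries lie in the union of the boundaries of $E$ and $F$, the pieces of spheres above, and one moving sphere. So their perimeters do not concentrate and are at most $P(E)+P(F)+C\,\eta/\ell+C\,\ell^2$. Apply this to each step of a chain from $\emptyset$ to $M$.
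\end{proof}

Call $N\subset M$ a \emph{minimizer} if $P(N)\leq P(F)$ whenever $|F\triangle N|\leq\eta$. By the regularity theory for perimeter, a minimizer is a compact domain whose boundary is empty or is a smooth two-sided stable minimal surface. The complement of a minimizer is also a minimizer.

Call $N$ a \emph{barrier} if $P(F\cap N)\leq P(F)$ whenever $|F\setminus N|\leq\eta$. Minimizers are barriers, because $P(F\cap N)+P(F\cup N)\leq P(F)+P(N)$. It is immediate that the intersection of two barriers is a barrier.

\begin{Lem}\label{l:descend}
If $N$ is a barrier and $E\subset N$, then there is a chain of subsets of $N$, of height $P(E)$, from $E$ to a minimizer.
\end{Lem}

\begin{proof}
The sets that can be reached from $E$ by such chains form a compact family in $L^1$. Let $E'$ have the least perimeter in this family. If $|F\triangle E'|\leq\eta$ and $P(F)<P(E')$, then $F\cap N$ belongs to the family and has smaller perimeter than $E'$. So $E'$ is a minimizer.
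\end{proof}

\subsection{A minimal surface of small area}

\begin{proof}[Proof of Theorem \ref{t:min}]
Set $a=51\,V^{2/3}\,(1+\int_M S_-^{3/2})^{1/3}$, and suppose that no closed embedded minimal surface has area at most $7a$. Then $W>7a$. By Lemma \ref{l:interp}, we can fix $\eta$ so that $w(M)>3a$.

Declare $E$ to be small if $w(E)\leq a$; this implies $P(E)\leq a$. Given any $E$ with $P(E)\leq a$, Lemma \ref{l:descend} joins it to a minimizer by a chain of height at most $a$. That minimizer has empty boundary, so it is $\emptyset$ or $M$. In the first case $E$ is small. In the second case, taking complements along the chain shows that $M\setminus E$ is small. This proves (T1). If three small sets covered all but volume $\eta$, then \eqref{e:union} would give $w(M)\leq3a$. This proves (T2).

Suppose that $\Sigma$ is disconnected and divides $M$ into two connected pieces. Then each component of $\Sigma$ is nonzero in $H_2(M;\mathbb Z_2)$. The least area cycle in a nonzero class is a smooth embedded minimal surface, so each component has area more than $a$. Proposition \ref{p:tangle} thus applies with $m=1$, and it contradicts the choice of $a$. Since $7\cdot51<400$, the theorem follows.
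\end{proof}

Corollary \ref{c:collapse} is the case $S\geq0$, since $400^{3/2}=8000$.

\subsection{The width}

We will bound $w$ for all minimizers at once. This is where Proposition \ref{p:tangle} is needed for manifolds with boundary.

\begin{proof}[Proof of Theorem \ref{t:width}]
If $M$ is flat, then the theorem is contained in \cite{Sa}. Otherwise, the Ricci flow approximates the metric smoothly by metrics with $S>0$. Since $W$ and $V$ depend continuously on the metric, we may assume that $S>0$.

Fix $\eta<V$. For each minimizer $N$, set
\begin{align}
a(N)=51\,(1+b_1(M))^{\frac13}\,|N|^{\frac23}\quad\text{and}\quad\Phi(N)=10\,P(N)+300\,a(N)\,.
\end{align}
We will show that
\begin{align}\label{e:claim}
w(N)\leq\Phi(N)\,.
\end{align}
Taking $N=M$ and letting $\eta\to0$ in Lemma \ref{l:interp} then proves the theorem.

The claim is trivial for $N=\emptyset$. A nonempty minimizer has volume more than $\eta$, so $a(N)$ has a positive lower bound. By induction, it suffices to prove \eqref{e:claim} for a nonempty $N$, assuming that it holds for all minimizers $N'$ with $\Phi(N')\leq\Phi(N)-a(N)$. Write $a=a(N)$ and $p=P(N)$, and set
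\begin{align}
\Lambda=\Phi(N)-2\,(p+a)=8\,p+298\,a\,.
\end{align}
Let $P_N$ be the perimeter in the interior of $N$. Declare $E\subset N$ to be small if $P_N(E)\leq a$ and $w(E)\leq\Lambda$.

\vskip1mm
\emph{Step 1: (T1) holds.} Suppose that $P_N(E)\leq a$. Then $P(E)\leq p+a$ and $P(E)+P(N\setminus E)\leq p+2a$. There are two cases.

Assume first that $p\geq4a$. After possibly replacing $E$ by $N\setminus E$, we have $P(E)\leq\frac34\,p$. Lemma \ref{l:descend} joins $E$ to a minimizer $N'\subset N$ by a chain of height at most $\frac34\,p$. Since
\begin{align}
\Phi(N')\leq\tfrac{15}2\,p+300\,a\leq\Lambda\,,
\end{align}
the inductive hypothesis gives $w(E)\leq\Lambda$.

Assume next that $p<4a$. Lemma \ref{l:descend} joins $E$ to a minimizer $E'\subset N$ by a chain in $N$ of height at most $5a$. If $|E'|\leq|N|/2$, set $N'=E'$. Otherwise, take complements in $N$ to get a chain of height at most $9a$ from $N\setminus E$ to the barrier $N\setminus E'$. Then use Lemma \ref{l:descend} inside this barrier to continue to a minimizer $N'$. In either case, one of $E$ and $N\setminus E$ is joined by a chain of height at most $9a$ to a minimizer $N'$ with $|N'|\leq|N|/2$. Since
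\begin{align}
\Phi(N')\leq90\,a+300\cdot2^{-\frac23}\,a\leq\Lambda\,,
\end{align}
the inductive hypothesis shows that this set is small.

\vskip1mm
\emph{Step 2: (T2) fails.} Suppose that it holds. By Lemma \ref{l:small}, some component $N_1$ of $N$ is not small. Then $N\setminus N_1$ is small, and so is its union with any small subset of $N_1$. It follows that the small subsets of $N_1$ form a tangle of order $a$ on $N_1$.

Since $S>0$, each component of the two-sided stable minimal surface $\partial N_1$ is a sphere or a projective plane, \cite{SY}. Mayer--Vietoris with real coefficients gives $b_1(N_1)\leq b_1(M)$. Proposition \ref{p:tangle} with $m=1+b_1(M)$ now contradicts the definition of $a$.

\vskip1mm
By Step 2, there are three small sets that cover all of $N$ except for volume at most $\eta$. Each has perimeter at most $p+a$ in $M$. So \eqref{e:union} gives $w(N)\leq\Lambda+2\,(p+a)=\Phi(N)$.
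\end{proof}

\subsection{Cutting a measure}

\begin{proof}[Proof of Corollary \ref{c:cut}]
Let $a$ be the right-hand side of \eqref{e:cut}, and suppose that there is no such $E$. Then the sets with $P(E)\leq a$ and $\mu(E)<\frac14$ satisfy (T1). Three of them leave uncovered a set of measure more than $\frac14$, so (T2) follows from absolute continuity. This contradicts Proposition \ref{p:tangle} with $m=1+b_1(M)$.
\end{proof}

\appendix

\section{Regularity of the free boundary}\label{s:app}

We prove Lemma \ref{l:reg}, adapting arguments of \cite{ACKS,DV} to a curved background. We work on $\hat N$, and $E$, $u$, $B$ denote the reflected objects. Restrict a competitor to each copy of $N$ and apply \eqref{e:locmin}. This gives an $r_0>0$, independent of $\eps$, so that
\begin{align}\label{e:A1}
\int|\nabla u|^2+\lambda\,P(E)\leq\int|\nabla v|^2+\lambda\,P(F)
\end{align}
whenever $E\triangle F$ lies in a ball of radius $r_0$, and $v\in H^1$ vanishes off $F$ and equals $T$ on $B$. Taking $v=u$ shows that
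\begin{align}\label{e:A2}
P(E)\leq P(F)\quad\text{if, in addition, }F\supset E\,.
\end{align}

\vskip1mm
\emph{Step 1: The complement is thick.} Let $Z$ be the closed set of points $z$ for which $f(r)=|B_r(z)\setminus E|$ is positive for all $r>0$. Apply \eqref{e:A2} to $E\cup B_r(z)$. This gives $P(E;B_r(z))\leq f'(r)$ for almost every small $r$, so the isoperimetric inequality gives $f^{2/3}\leq C\,f'$. Hence
\begin{align}\label{e:dens}
|B_r(z)\setminus E|\geq c\,r^3\quad\text{for }z\in Z\text{ and }r\leq r_0\,,
\end{align}
with $c$ independent of $\eps$. By Lebesgue's density theorem, $E$ agrees almost everywhere with the open set $\Omega=\hat N\setminus Z$.

\vskip1mm
\emph{Step 2: The pole is interior.} Let $v$ be the harmonic replacement of $u$ in $B_{4\eps}(x)\setminus B$. Using $F=E\cup B_{4\eps}(x)$ in \eqref{e:A1} gives
\begin{align}
\int|\nabla(u-v)|^2=\int|\nabla u|^2-\int|\nabla v|^2\leq C\,\eps^2 .
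\end{align}
The Poincar\'e inequality then gives $\int(u-v)^2\leq C\,\eps^4$. By the maximum principle and Lemma \ref{l:exist}, $v\geq c\,T\geq c/\eps$ on $B_{3\eps}(x)$. Therefore $|B_{3\eps}(x)\setminus E|\leq C\,\eps^6$. For small $\eps$, this and \eqref{e:dens} show that $Z$ misses $B_{2\eps}(x)$. From now on $\eps$ is fixed, and constants may depend on it.

\vskip1mm
\emph{Step 3: The potential is continuous.} Clearly $u$ is harmonic in $\Omega\setminus\overline B$. Comparing $u$ with $(u-s\,\xi)_+$ for test functions $\xi\geq0$ shows that $u$ is subharmonic off $\overline B$. Let $z\in Z$. The weak Harnack inequality for $\sup_{B_r(z)}u-u$, together with \eqref{e:dens}, gives
\begin{align}
\sup_{B_{r/2}(z)}u\leq(1-c)\sup_{B_r(z)}u
\end{align}
for small $r$. So $u$ is continuous and vanishes on $Z$.

\vskip1mm
\emph{Step 4: The domain is weakly mean convex.} Suppose that $y\in Z$, and that $h$ is smooth near $y$ with $h(y)=0$, $\nabla h(y)\neq0$ and $\{h<0\}\subset\Omega$. We claim that the field $\nu=\nabla h/|\nabla h|$ has $\dv\nu\geq0$ at $y$.

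If not, add $\dist(\cdot,y)^4$ to $h$, and choose a small ball $B'$ around $y$ on which $\dv\nu<0$. For small $s>0$, the set $Y=Z\cap B'\cap\{h<s\}$ has positive volume and is compactly contained in $B'$. For almost every such $s$, the divergence theorem gives
\begin{align}
0>\int_Y\dv\nu\geq\Area(Z\cap B'\cap\{h=s\})-P(E;B'\cap\{h<s\})\,.
\end{align}
The right-hand side is $P(E\cup Y)-P(E)$, contradicting \eqref{e:A2}.

\vskip1mm
\emph{Step 5: The potential grows linearly.} Let $d=\dist(\cdot,Z)$, and choose $k>0$ with $\Ric\geq-k$. Suppose that a smooth function $\varphi$ touches $d$ from below at a point $z$, and that $\ell=d(z)$ is positive and less than the injectivity radius. We claim that
\begin{align}\label{e:visc}
|\nabla\varphi|(z)=1\qquad\text{and}\qquad\Delta\varphi(z)\leq k\,\ell\,.
\end{align}
Let $y\in Z$ be a nearest point to $z$. Then $\varphi$ also touches $\dist(\cdot,y)$ from below. So $\nu=-\nabla\varphi(z)$ is the unit vector pointing toward $y$, and $\Hess_\varphi\leq\Hess_{\dist(\cdot,y)}$ at $z$. After subtracting an arbitrarily small multiple of $\dist(\cdot,z)^2$ from $\varphi$, we may assume that this inequality is strict.

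The surface $\Sigma=\{\varphi=\ell\}$ then has no focal point on the segment from $z$ to $y$, including at $y$. Near this segment, its parallel surfaces at distance less than $\ell$ lie in $\Omega$, since $d\geq\ell$ on $\Sigma$. By Step 4, the parallel surface at distance $\ell$ has nonnegative mean curvature at $y$. By the Riccati equation, the mean curvature increases by at most $k\,\ell$ along the segment. Hence, at $z$,
\begin{align}
-k\,\ell\leq H_\Sigma=-\Delta\varphi+\Hess_\varphi(\nu,\nu)\leq-\Delta\varphi\,,
\end{align}
which proves \eqref{e:visc}.

Now set $\zeta(s)=s-s^2$. Fix $\ell_0>0$ smaller than $\eps$, $1/4$, $1/k$ and the injectivity radius, and choose $L$ with $L\,\zeta(\ell_0)\geq T$. Suppose that $u-L\,\zeta(d)$ has a positive maximum $c_0$ on $\{d\leq\ell_0\}$. It is attained at a point $z$ with $0<d(z)<\ell_0$, and $\varphi=\zeta^{-1}((u-c_0)/L)$ touches $d$ from below there. Then \eqref{e:visc} gives
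\begin{align}
0=\frac{\Delta u(z)}{L}=\zeta'\,\Delta\varphi+\zeta''\leq k\,\ell_0-2<0\,.
\end{align}
This contradiction shows that $u\leq L\,d$ near $Z$.

\vskip1mm
\emph{Step 6: Smoothness.} Let $z\in\partial\Omega$, and suppose that $E\triangle F\subset B_r(z)$ with $r$ small. Step 5 and the Caccioppoli inequality give
\begin{align}
\int_{B_{2r}(z)}\left(|\nabla u|^2+r^{-2}\,u^2\right)\leq C\,r^3 .
\end{align}
Let $v$ be $u$ times a cutoff that vanishes on $B_r(z)$ and equals one off $B_{2r}(z)$. Then \eqref{e:A1} gives $P(E)\leq P(F)+C\,r^3$. In dimensions at most seven, a set with this almost minimizing property has $C^{1,\alpha}$ boundary, \cite{T}; see also \cite{Mg}. Thus $\partial\Omega$ is $C^{1,\alpha}$, and $u$ is $C^{1,\alpha}$ up to $\partial\Omega$.

Finally, deform $E$ and $u$ by the flow of a vector field $\xi$ supported in a small ball centered on $\partial\Omega$. If $\nu$ is the outward normal, then the first variation of the Dirichlet energy is $-\int_{\partial\Omega}|\nabla u|^2\,\langle\xi,\nu\rangle$. So \eqref{e:A1} gives $\lambda\,H=|\nabla u|^2$ in the weak sense. Applying the Schauder estimates alternately to this equation and to $\Delta u=0$ shows that $\partial\Omega$ and $u$ are smooth. This proves Lemma \ref{l:reg}.

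\end{document}
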